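\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\bA{\mathbb A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\vre{\varepsilon}
\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\vol{\operatorname{vol}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Lip{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

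\title[Optimal equidistribution]{The optimal rate of equidistribution\\ for dense arithmetic subgroups of $\SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider dense $S$-arithmetic subgroups of $\SL_n$ over an arbitrary number field, acting by translations, and determine the best exponent in the quantitative equidistribution of all their orbits. For $N$ orbit points on a group of dimension $d$, the error against a H\"older function of exponent $a$ is $N^{-a/d+o(1)}$, and no set of $N$ points does better. This holds for all $a\le1$ if the height cut-off is smooth or non-Archimedean, and for all small $a$ otherwise. The result is unconditional, and it yields a ratio ergodic theorem with the same rate. The main step is an elementary proof of the Sarnak--Xue counting bound for $\SL_n$, uniform in the level and in the Archimedean aspect. The method also proves a conjecture of Habegger, Ostafe and Shparlinski on integer matrices with a given characteristic polynomial.
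\end{abstract}

\maketitle

\section{Equidistribution beyond the spectral gap}

Let $\Gamma$ be a countable dense subgroup of a locally compact group of dimension $d$. Left translation by $\Gamma$ is isometric for any left-invariant metric, and it preserves a Haar measure which may be infinite. Order $\Gamma$ by a height, and average a compactly supported H\"older function of exponent $a$ over the first $N$ points of an orbit that fall in a fixed compact set. Two general facts bear on the size of the error.
\begin{enumerate}
\item A spectral gap gives an error $N^{-\theta}$, with $\theta>0$ depending on the gap.
\item A set of $N$ points leaves most of the space at distance $\gg N^{-1/d}$, so the error cannot be uniformly smaller than $N^{-a/d}$.
\end{enumerate}
We show that for $S$-arithmetic subgroups of $\SL_n$ the exponent in (2) is attained.

\subsection{Historical background}

The study of dense orbits of groups of isometries goes back to Arnol'd and Krylov \cite{AK}, Kazhdan \cite{K} and Guivarc'h \cite{Gu}. For dense $S$-arithmetic groups the limiting distribution was found by Gorodnik and Weiss \cite{GW}. Gorodnik and Nevo \cite[Th.~1.5]{GN} proved that every orbit approaches it at an exponential rate. Their method \cite[Th.~2.5]{GN} converts an error $E$ in the mean ergodic theorem into an error $E^{a/(a+d)}$ at every point. Even with square root cancellation, this gives less than half of the exponent $a/d$.

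On compact Lie groups of dimension $d\ge3$, Borda \cite{B} converts an operator norm $E$ into an error $E^{2a/d}$, which is optimal when a Ramanujan bound holds. Discrepancy estimates in terms of the spectral gap are given in \cite{GN2}. For $\SL_2$ the Ramanujan conjecture is open, and for $\SL_n$ with $n\ge3$ the automorphic spectrum is not tempered, so arguments based on the gap alone do not reach $a/d$.

Sarnak and Xue \cite{SX} proposed density estimates as a substitute for temperedness (see also \cite{GK}). Such estimates have given optimal Diophantine exponents, in the sense of \cite{GGN}, for forms of $\SL_2$ \cite{FGN}. They have also done so for $\SL_n(\ZZ[1/p])$ acting on $\SL_n(\RR)/\mathrm{SO}_n(\RR)$, by work of Jana and Kamber \cite{JK} and of Assing and Jana \cite{AJ}. These results, which are the closest to ours, measure how fast a typical orbit becomes dense. We are concerned with how fast every orbit becomes equidistributed in the group itself.

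\subsection{Spaces with infinite measure: the optimal exponent}

Let $F$ be a number field and $n\ge2$. The absolute values $|\cdot|_v$ are normalized so that the product formula holds. On $F_v^n$ and its exterior powers, $|\cdot|_v$ denotes the max-norm, the Euclidean norm or the square of the Hermitian norm, according as $v$ is finite, real or complex. For matrices it denotes the associated operator norm.

Let $S$ be a finite set of places containing the Archimedean ones, and write $S=T\sqcup V$ with $T$ and $V$ nonempty. Put
$$
G_T=\prod_{v\in T}\SL_n(F_v),\qquad G_V=\prod_{v\in V}\SL_n(F_v),\qquad G=G_T\times G_V .
$$
The group $\Gamma=\SL_n(O_S)$ is a lattice in $G$, and it is dense in $G_T$. We normalize the Haar measure $m=m_T\otimes m_V$ so that $\Gamma$ has covolume one. Let $d_v$ be the local degree of $F$ at $v$. We give $G_T$ the metric $\dist(g,g')=\max_{v\in T}|g_v-g'_v|_v^{1/d_v}$, which on compact sets is equivalent to the standard invariant metrics. Small balls of radius $r$ have measure $\asymp r^d$, where
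$$
d=(n^2-1)\sum_{v\in T}d_v .
$$
For compact $\Omega\subset G_T$ and $a\in(0,1]$, let $C^a(\Omega)_1$ be the set of real functions on $G_T$ supported in $\Omega$ whose $a$-H\"older norm (supremum plus seminorm) is at most one.

Fix a faithful representation $\tau$ of $\SL_n$ over $F$ and a set $R$ with $V\subset R\subset S$. Define the height
$$
H(g)=\prod_{v\in R}\|\tau(g_v)\|_v ,
$$
where $\|\cdot\|_v$ is the max-norm at finite places and the $d_v$-th power of the Euclidean norm at Archimedean places. By the Cartan integration formula (see \cite{GW}), there is $\alpha>0$ such that
\begin{equation}\label{eq:alpha}
m_V(\{g\in G_V:\log H(g)<t\})=e^{\alpha t+o(t)} .
\end{equation}
For the standard representation, $\alpha=n(n-1)$. Given a cut-off $w:\RR\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, we put $w_t(g)=w(\log H(g)-t)$ and
$$
E_t(f,x)=\sum_{\gamma\in\Gamma}w_t(\gamma)f(\gamma x)-\int_G w_t(g)f(g_Tx)\,dm(g),\qquad x\in G_T .
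$$

\begin{theorem}\label{th:main}
Let $\Omega\subset G_T$ be compact and let $\delta>0$.
\begin{enumerate}
\item If $w$ is smooth, then for every $a\in(0,1]$,
\begin{equation}\label{eq:main}
E_t(f,x)=O\left(e^{(1-a/d+\delta)\alpha t}\right)
\end{equation}
uniformly over $t\ge0$, $f\in C^a(\Omega)_1$ and $x\in\Omega$.
\item If $w$ is the indicator function of $(-\infty,0)$, then \eqref{eq:main} holds for every $a\in(0,a_0]$, where $a_0>0$ depends only on $F,n,S,T$ and $H$. When $R$ contains no Archimedean place, $a_0=1$.
\item The exponent is best possible. If $\Omega$ has nonempty interior, then for every $w$, $a\in(0,1]$ and $x$ there is $f\in C^a(\Omega)_1$ for which $E_t(f,x)$ is not $O(e^{(1-a/d-\delta)\alpha t})$.
\end{enumerate}
\end{theorem}

The setting of \cite[Th.~1.5]{GN} for $\SL_n$ is part (2) with $R=S$. For $a\le a_0$, the supremum of the admissible exponents $\theta_a$ in the error term is thus exactly $a\alpha/d$. We keep the volume integral as the main term, because it may have secondary terms, or oscillate, on a scale larger than our error.

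For example, take $\Gamma=\SL_n(\ZZ[1/p])$, $T=\{\infty\}$ and $R=V=\{p\}$. Let $q$ be a power of $p$, and let $N_q=q^{n(n-1)+o(1)}$ be the volume of the set of $g\in\SL_n(\QQ_p)$ with $|g|_p\le q$. Then for every $a\le1$ and every $x\in\SL_n(\RR)$,
$$
\frac1{N_q}\sum_{\gamma\in\Gamma:\,|\gamma|_p\le q}f(\gamma x)=\int_{\SL_n(\RR)}f\,dm_T+O\left(q^{-\frac{an}{n+1}+\delta}\right).
$$
The theorem also covers $\SL_n(\ZZ[\sqrt2])$ acting on $\SL_n(\RR)$. Taking $T=\{p\}$ and $V=\{\infty\}$, it covers the profinite action of $\SL_n(\ZZ)$ on $\SL_n(\ZZ_p)$, which is a case of \cite[Th.~1.2(2)]{GN}.

\begin{remark}
One expects the exponent $a/d$ for all the semisimple groups considered in \cite{GN}. We prove it only for $\SL_n$. We also do not obtain $a_0=1$ for sharp Archimedean cut-offs, where the question includes the error term in the lattice point problem.
\end{remark}

\subsection{Dense groups of isometries: the ratio theorem}

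Kazhdan's problem concerns ratios of orbit sums. Theorem \ref{th:main} sharpens \cite[Cor.~1.6]{GN} for $\SL_n$ as follows.

\begin{cor}\label{c:ratio}
Let $w$ and $a$ be as in Theorem \ref{th:main}(1) or (2). Let $f_1,f_2\in C^a(\Omega)_1$, where $f_2\ge0$ is not identically zero. Then for large $t$, uniformly over $x_1,x_2\in\Omega$,
$$
\frac{\sum_{\gamma}w_t(\gamma)f_1(\gamma x_1)}{\sum_{\gamma}w_t(\gamma)f_2(\gamma x_2)}
=\frac{\int_Gw_t(g)f_1(g_Tx_1)\,dm(g)}{\int_Gw_t(g)f_2(g_Tx_2)\,dm(g)}+O\left(e^{-(a/d-\delta)\alpha t}\right).
$$
If $R=V$, the main term equals $\int f_1\,dm_T/\int f_2\,dm_T$.
\end{cor}

\subsection{Counting matrices close to the identity}

The arithmetic input for Theorem \ref{th:main} is the following estimate, in which $V$ may be any nonempty finite set of places. For $g\in G_V$, put
$$
\Delta_v(g)=\prod_{j=1}^{n-1}|\wedge^jg_v|_v,\qquad \Delta(g)=\prod_{v\in V}\Delta_v(g).
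$$
The set $\{\Delta\le Y\}$ has volume $Y^{2+o(1)}$.

\begin{theorem}\label{th:count}
For $v\notin V$ let $\vre_v\in|F_v^\times|_v$ satisfy $\vre_v\le1$, with equality for almost all $v$, and put $\vre=\prod_{v\notin V}\vre_v$. For $Y\ge1$ and $\delta>0$, the number of $\gamma\in\SL_n(F)$ such that
\begin{equation}\label{eq:set}
\Delta(\gamma)\le Y\quad\hbox{and}\quad|\gamma-1|_v\le\vre_v\ \hbox{ for all }v\notin V
\end{equation}
is $\ll_{F,n,V,\delta}(Y/\vre)^\delta\left(Y^2\vre^{n^2-1}+Y\right)$.
\end{theorem}

When $V$ is the set of Archimedean places, this is the Sarnak--Xue bound for principal congruence subgroups of $\SL_n$ over $F$. For $F=\QQ$ and norm balls, that case was proved with the Kuznetsov formula by Assing, Blomer and Nelson \cite[\S1.4]{ABN}, following \cite{AB,JK2}. The spectral counterpart of the case $F=\QQ$, $V=\{p\}$ is the subject of \cite{AJ}.

Our proof uses no automorphic forms. It counts one conjugacy class at a time, and it also gives the following.

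\begin{cor}\label{c:char}
For every monic $\chi\in\ZZ[X]$ of degree $n$ and every $Y\ge1$, the number of matrices in $\Mat_n(\ZZ)$ with characteristic polynomial $\chi$ and entries bounded by $Y$ is $O_{n,\delta}(Y^{n(n-1)/2+\delta})$, uniformly in $\chi$.
\end{cor}

This was conjectured by Habegger, Ostafe and Shparlinski \cite[Conj.~1.1]{HOS}. Habegger \cite{Ha} proved it for $n=3$, and Browning, Gundlach and Sawin \cite{BGS} obtained a weaker uniform bound for $n\ge4$.

Theorem \ref{th:count} is proved in Section \ref{sec:count}, and the other results above in Section \ref{sec:last}.

\section{The two main estimates}\label{sec:two}

From now on $\delta$ denotes an arbitrarily small positive number, which may change from line to line, and implied constants may depend on it.

\subsection{Conjugacy classes}

Let $\bA$ be the ring of adeles of $F$, and let $|\cdot|$ be the idele norm. For finite $v$, let $O_v$ be the ring of integers, $\mathfrak p_v$ its maximal ideal and $q_v=|O_v/\mathfrak p_v|$. The Haar measures on $F_v$ and $F_v^\times$ give mass one to $O_v$ and $O_v^\times$. Let $K_v$ be the standard maximal compact subgroup of $\GL_n(F_v)$, and let $U$ be the group of upper unitriangular matrices. We fix a bounded neighbourhood $\cU=\cU_\infty\times\prod_{v<\infty}K_v$ of the identity in $\GL_n(\bA)$ which injects into $\GL_n(\bA)/\GL_n(F)$.

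Let $\gamma_0\in\Mat_n(F)$ be in rational canonical form. It is block diagonal, and its blocks are the companion matrices of polynomials $c_1,\dots,c_k$ with $c_{j+1}\mid c_j$. Each block has ones below the diagonal and the coefficients in its last column.

\begin{definition}\label{def:hess}
An index $i\in\{1,\dots,n\}$ is \emph{initial} if it is the first index of a block, \emph{final} if it is the last one, and \emph{free} if it is not initial. For a diagonal matrix $z=(z_1,\dots,z_n)$ over $F_v$, put
$$
\cH(z)=\{zy\gamma_0y^{-1}z^{-1}:\ y\in U(F_v)\}.
$$
The \emph{free entries} of $h\in\cH(z)$ are the $h_{il}$ with $i$ free and $l\ge i$.
\end{definition}

Every $h\in\cH(z)$ is a Hessenberg matrix, that is, $h_{il}=0$ for $l<i-1$. Moreover $h_{i,i-1}=z_i/z_{i-1}$ if $i$ is free, and $h_{i,i-1}=0$ if $i>1$ is initial. By Lemma \ref{l:coord} below, the free entries are coordinates on $\cH(z)$. We write $\vol$ for the additive Haar measure in these coordinates.

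\begin{theorem}\label{th:class}
Let $\Sigma$ be a finite set of places containing the Archimedean ones. Let $\cB=\prod_v\cB_v$, where $\cB_v=\Mat_n(O_v)$ for $v\notin\Sigma$. For $v\in\Sigma$, let $\cB_v$ be a compact subset of $\{h:|h|_v\le Q_v\}$, with $Q_v\ge1$, which is invariant under conjugation by $K_v$. Put
$$
Q=\prod_{v\in\Sigma}Q_v,\qquad\mu_v=\sup_z\,\vol(\cH(z)\cap\cB_v).
$$
Let $\cN$ be the set of $\GL_n(F)$-conjugates $\gamma$ of $\gamma_0$ such that $g\gamma g^{-1}\in\cB$ for all $g\in\cU$. Then
$$
|\cN|\le C^{|\Sigma|}\,Q^\delta\prod_{v\in\Sigma}\mu_v ,
$$
where $C$ depends only on $F$, $n$ and $\delta$.
\end{theorem}

\begin{remark}
Averaging a count over small translates is a standard device (see \cite{EM}). Unfolding a conjugacy class with the help of a cyclic vector is the idea behind the zeta integrals of Jacquet and Zagier \cite{JZ} and of Yun \cite{Y}. We bound such an integral in Hessenberg coordinates, which treats all classes alike and involves no discriminants.
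\end{remark}

\subsection{Single translates}

For $\Phi$ bounded and compactly supported on $G$, put
$$
\cE(\Phi)=\sum_{\gamma\in\Gamma}\Phi(\gamma)-\int_G\Phi\,dm .
$$
We write $[g]$ for the Dirac mass at $g$, and $K$ for the standard maximal compact subgroup of $G_V$. Fix a product $K^1$ of proper principal congruence subgroups at the finite places of $V$, under which $H$ is bi-invariant.

\begin{definition}
A family of functions on $G_V$ is \emph{$\ell$-bounded} if its members are bi-$K^1$-invariant, are supported in a common compact set, and have uniformly bounded continuous derivatives of order $\le\ell$ at the Archimedean places of $V$.
\end{definition}

\begin{theorem}\label{th:mix}
There is $\ell_1$ with the following property. Let $\psi,\psi'$ range over an $\ell_1$-bounded family, and let $\Omega\subset G_T$ be compact. Then for all Lipschitz functions $f\in C^1(\Omega)_1$ and all $g\in G_V$,
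$$
\cE\big(f\otimes(\psi*[g]*\psi')\big)\ll\Delta(g)^{-2/d+\delta}.
$$
\end{theorem}

\section{Proof of the bound for a conjugacy class}

In this section we prove Theorem \ref{th:class}. Let $U_0\subset U$ be the group of block upper triangular matrices which have identity diagonal blocks and commute with $\gamma_0$.

\begin{lemma}\label{l:coord}
For $y\in U$ put $h=y\gamma_0y^{-1}$.
\begin{enumerate}
\item The final rows of $y$, together with the free entries of $h$, are coordinates on $U$. In them, Haar measure is the additive Haar measure.
\item The matrix $h$ is determined by its free entries, and its $i$-th row depends only on the free entries in rows $\ge i$.
\item Every coset in $U(\bA)/U_0(F)$ contains an element whose final rows have their entries to the right of the diagonal in a fixed fundamental domain for $\bA/F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_i$ be the rows of $y$, and let $\mathbf e_i$ be the standard row vectors. For free $i$, the relation $hy=y\gamma_0$ reads
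\begin{equation}\label{eq:rows}
y_{i-1}=y_i\gamma_0-\sum_{l\ge i}h_{il}y_l .
\end{equation}
The rows $y_i,\dots,y_n$ form a unitriangular basis of the span of $\mathbf e_i,\dots,\mathbf e_n$, and $y_i\gamma_0-\mathbf e_{i-1}$ lies in this span. Hence, once these rows are given, \eqref{eq:rows} is an affine bijection of determinant $\pm1$ between $(h_{il})_{l\ge i}$ and $y_{i-1}$. The rows $y_{i-1}$ with $i$ free are exactly the non-final rows. This proves (1).

Let $e$ be the final index of the $j$-th block. Under right multiplication by $\gamma_0$, the vector $\mathbf e_e$ generates this block and has annihilator $c_j$. The polynomial $c_j$ also annihilates all later blocks. So for every row vector $p$ supported on the later blocks, there is $u\in U_0$ which sends $\mathbf e_e$ to $\mathbf e_e+p$ and fixes the other blocks. Replacing $y$ by $yu$ adds $p$ to $y_e$, and changes neither $h$ nor the rows below $y_e$.

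Treating the final rows from the bottom upwards, we obtain (3). In the same way we can arrange that $y_e=\mathbf e_e$ for all final $e$. Then by \eqref{eq:rows} the rows $y_l$ with $l\ge i-1$ are determined by the free entries in rows $\ge i$. They in turn determine the $i$-th row of $h$, which proves (2).
\end{proof}

Write $g\in\GL_n(\bA)$ in Iwasawa form $g=kzy$, with $k\in\prod_vK_v$, $z$ diagonal and $y\in U(\bA)$. Then
\begin{equation}\label{eq:haar}
dg=\prod_{i<l}|z_i/z_l|\;dk\,d^\times z\,dy .
\end{equation}
Here $|z_i|_v$ is the norm of the $i$-th column of $g_v$ modulo the span of the preceding columns. Let $\cR$ be the set of ideles with $|\cdot|_v\le1$ at the finite places and $|\cdot|_v\le C_1$ at the Archimedean ones, where $C_1$ is a large constant. For $\eta\in(0,1)$ we define
$$
W(g)=\prod_{s\ {\rm initial}}\Big(1_{\cR}(z_s)\,|z_s|^\eta\prod_{l\ge s}|z_l|\Big)\prod_{i\ {\rm free}}|z_i/z_{i-1}|^\eta .
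$$

\begin{lemma}\label{l:lower}
For $\gamma\in\cN$ and $g\in\cU$,
$$
\sum_{\xi\in\GL_n(F)/U_0(F):\ \xi\gamma_0\xi^{-1}=\gamma}W(g\xi)\gg Q^{-C_2\eta},
$$
where $C_2$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $z$ be the diagonal part of $g\xi$, and suppose that $W(g\xi)\ne0$. Then $|z_s|\ll1$ for initial $s$. For free $i$, the ratio $z_i/z_{i-1}$ is an entry of a matrix in $\cB$, so $|z_i/z_{i-1}|\le Q$. Thus $|z_i|\ll Q^n$ for all $i$. Since $\prod_i|z_i|=|\det g|\asymp1$, we also have $|z_i|\gg Q^{-n^2}$. The factors with exponent $\eta$ therefore contribute $\gg Q^{-C_2\eta}$, and it remains to bound the sum from below by a constant when $\eta=0$.

We construct $\xi$ block by block, regarding $F^n$ as an $F[X]$-module through $\gamma$. Suppose that we have a direct summand $E$ such that $F^n/E$ has invariant factors $c_j,\dots,c_k$. Put $s=\dim E+1$. Call $\bar\xi_s\in F^n/E$ \emph{admissible} if its annihilator is $c_j$. An admissible vector generates a direct summand of $F^n/E$, with quotient of type $c_{j+1},\dots,c_k$, so the construction can be continued. Each completed sequence of admissible vectors lifts to the initial columns of a matrix $\xi$ with $\xi\gamma_0\xi^{-1}=\gamma$. Different sequences give different cosets of $U_0(F)$.

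Let $\cD\subset\bA^n$ be the product of the local unit balls, and let $\bar\cD$ be the image of $g^{-1}\cD$ in $\bA\otimes(F^n/E)$. Normalize the measure so that $F^n/E$ has covolume one. Using the columns $\xi_s,\dots,\xi_n$ as a basis, we see that $\bar\cD$ has measure $\asymp\prod_{l\ge s}|z_l|^{-1}$. This product depends only on $E$ and $g$. By the pigeonhole principle, $\bar\cD-\bar\cD$ contains $\gg\prod_{l\ge s}|z_l|^{-1}$ points of $F^n/E$.

The non-admissible vectors lie in at most $n$ proper subspaces, one for each irreducible factor of $c_j$. A nonzero polynomial of degree at most $n$ does not vanish identically on $\{0,\dots,n\}^n$. Hence each of our points becomes admissible after adding the image of some vector from this grid. The resulting vector has $z_s\in\cR$, provided $C_1$ is large enough.

We thus have $\gg\prod_{l\ge s}|z_l|^{-1}$ choices at the step with initial index $s$, and each carries the weight $\prod_{l\ge s}|z_l|$. Summing over the last block first and then working backwards proves the claim.
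\end{proof}

\begin{proof}[Proof of Theorem \ref{th:class}]
The function $\Psi(g)=W(g)1_\cB(g\gamma_0g^{-1})$ is nonnegative and right $U_0(F)$-invariant. By Lemma \ref{l:lower} and unfolding,
$$
Q^{-C_2\eta}|\cN|\ll\int_{\cU}\sum_{\xi\in\GL_n(F)/U_0(F)}\Psi(g\xi)\,dg\le\int_{\GL_n(\bA)/U_0(F)}\Psi(g)\,dg=:I .
$$
We compute $I$ using \eqref{eq:haar} and Lemma \ref{l:coord}. The integrals over $k$ and over the final rows of $y$ contribute $O(1)$. Conjugation by $z$ multiplies the entry $(i,l)$ by $z_i/z_l$. So passing to the free entries of $zy\gamma_0y^{-1}z^{-1}$ cancels the factors of \eqref{eq:haar} with $i$ free. What remains is $\prod_{s\ {\rm initial}}\prod_{l>s}|z_s/z_l|$.

Use as variables the $z_s$ with $s$ initial and $\beta_i=z_i/z_{i-1}$ with $i$ free. We obtain $I\ll\prod_vI_v$, where
$$
I_v=\int_{(F_v^\times)^n}\vol(\cH(z)\cap\cB_v)\prod_{s}1_{\cR_v}(z_s)|z_s|_v^{\,n-s+1+\eta}\,d^\times z_s\prod_{i}|\beta_i|_v^\eta\,d^\times\beta_i ,
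$$
and $\cR_v$ is the local factor of $\cR$. For $v\in\Sigma$ the integrand vanishes unless $|\beta_i|_v\le Q_v$. Hence $I_v\le C_\eta Q_v^{n\eta}\mu_v$, with $C_\eta$ independent of $v$.

Let $v\notin\Sigma$. Then the $\beta_i$ must be integral, and $\vol(\cH(z)\cap\cB_v)\le1$. Suppose that some $\beta_i$ lies in $\mathfrak p_v$. Modulo $\mathfrak p_v$, every $h\in\cH(z)\cap\cB_v$ is then block triangular, with a diagonal block on the indices $i,\dots,n$. The characteristic polynomial of this block divides that of $\gamma_0$ modulo $\mathfrak p_v$. So its trace takes at most $2^n$ values in the residue field. By Lemma \ref{l:coord}(2), this trace is the free entry $h_{ii}$ plus a function of the free entries in lower rows. It follows that $\vol(\cH(z)\cap\cB_v)\le2^n/q_v$ in this case. Therefore
$$
I_v\le(1-q_v^{-1-\eta})^{-n}\Big(1+\frac{2^n}{q_v}\big((1-q_v^{-\eta})^{-n}-1\big)\Big)\le1+O_\eta(q_v^{-1-\eta}).
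$$
The product of these factors converges. Taking $\eta$ small proves the theorem.
\end{proof}

\section{Proof of the counting estimate}\label{sec:count}

To prove Theorem \ref{th:count}, we first estimate $\mu_v$ for $v\in V$ and then count the conjugacy classes that occur. Let $\det\gamma_0=1$. For initial $s$, let $D_s\in F^\times$ be the determinant of the submatrix of $\gamma_0$ on the indices $s,\dots,n$. It is the same for every $h\in\cH(z)$.

\begin{lemma}\label{l:local}
Let $v\in V$, $Y_v\ge1$ and $\cB_v=\{h\in\SL_n(F_v):\Delta_v(h)\le Y_v\}$. Then
$$
\mu_v\ll Y_v^{1+\delta}\prod_{s\ {\rm initial}}|D_s|_v^{-1}.
$$
\end{lemma}

\begin{proof}
Let $A_j$ consist of the last $j$ rows of $h\in\cH(z)\cap\cB_v$, and put $P_{j,l}=|\wedge^lA_j|_v$ for $0\le l\le j$. Since $\det h=1$,
$$
Y_v^{-1}\le|\wedge^{n-l}h|_v^{-1}\le P_{j,l}\le|\wedge^lh|_v\le Y_v .
$$
We split $\cH(z)\cap\cB_v$ into $O(Y_v^\delta)$ pieces, on each of which every $P_{j,l}$ is within a factor $2$ of a constant $p_{j,l}$. Fix a nonempty piece, and put $\Pi_j=\prod_{l=1}^jp_{j,l}$ and $\Pi_0=1$. Then $\Pi_n\ll Y_v$.

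Let $i=n-j+1$ be free, and fix the rows below the $i$-th. They are supported in the last $j$ columns. Let $x\in F_v^j$ be the vector of free entries of row $i$. By the Cartan decomposition, isometric operations on the rows of $A_{j-1}$ and on the last $j$ columns make $A_{j-1}$ diagonal, with entries of non-increasing size and a zero last column. Let $x'$ be the image of $x$ under the column operation. For $1\le l\le j$, take the minor formed by $x'$, the first $l-1$ rows of the diagonal matrix and its first $l$ columns. It shows that
$$
|x'_l|_v\,P_{j-1,l-1}\le P_{j,l}.
$$
Hence $x$ is confined to a set of measure $\ll\Pi_j/\Pi_{j-1}$. By Lemma \ref{l:coord}(2) and Fubini's theorem, our piece has volume
$$
\ll\prod_{j:\ n-j+1\ {\rm free}}\Pi_j/\Pi_{j-1}.
$$

Now let $s=n-j+1$ be initial. Then $P_{j,j}=|D_s|_v$, and $P_{j,l}\ge P_{j-1,l}$ for $l<j$. So $\Pi_j/\Pi_{j-1}\gg|D_s|_v$. The product of $\Pi_j/\Pi_{j-1}$ over all $j$ is $\Pi_n$, and the claim follows.
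\end{proof}

\begin{lemma}\label{l:concave}
Let $x_0,\dots,x_M$ be a concave sequence with $x_0=x_M=0$, and put $\bar x=\sum_ix_i$. Then the $l$-th smallest of $x_1,\dots,x_{M-1}$ is at least $(l+1)\bar x/(M^2-1)$.
\end{lemma}

\begin{proof}
Call this term $y$. By concavity, we may take the $l$ smallest terms to be the first $p$ and the last $p'$, where $p+p'=l$. For $0<j<M-l$, concavity also gives
$$
x_{p+j}\le y\Big(1+\min\Big\{\frac jp,\frac{M-l-j}{p'}\Big\}\Big),
$$
where a fraction with zero denominator is omitted. The sum of these minima is at most $(M-l)^2/(2l)$, the area of the triangle under their graph. Since $(M-l)/(2l)\le(M-1)/(l+1)$, we get
$$
\bar x\le y\Big(M-1+\frac{(M-1)(M-l)}{l+1}\Big)=y\,\frac{M^2-1}{l+1}.\qedhere
$$
\end{proof}

Let $\gamma$ satisfy \eqref{eq:set}. For $v\notin V$, its eigenvalues $\lambda$ satisfy $|\lambda-1|_v\le\vre_v\le1$, and their product is one. So they are units at the finite places outside $V$, and of size $\asymp1$ at the Archimedean ones. By the product formula,
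\begin{equation}\label{eq:unit}
\prod_{v\in V}|D|_v\asymp1\quad\hbox{whenever $D\in F$ is a product of some of the eigenvalues.}
\end{equation}

\begin{lemma}\label{l:poly}
Let $2\le M\le n$. The number of polynomials of degree $M$ that occur as the minimal polynomial of some $\gamma$ satisfying \eqref{eq:set} is
$$
\ll Y^\delta\Big(Y^{\frac{M-1}{n-1}}\vre^{\frac{(M-1)(M+2)}2}+\vre^{-\frac{M(M-1)}2}\Big).
$$
\end{lemma}

\begin{proof}
Let $c=\sum_{i=0}^M\omega_iX^{M-i}$ be such a polynomial, with $\omega_0=1$. For $v\in V$, let $\nu_{v,1}\ge\dots\ge\nu_{v,M}$ be the logarithms of the $v$-adic absolute values of its roots. They lie in $[-\log Y,\log Y]$. We sort the polynomials into $O(Y^\delta)$ families according to the integer parts of the $\nu_{v,r}$. Fix a family and one of its members, and put
$$
x_i=\sum_{v\in V}\Big(\sum_{r\le i}\nu_{v,r}-\frac iM\sum_{r\le M}\nu_{v,r}\Big).
$$
This sequence is concave, $x_0=x_M=0$, and
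$$
\bar x=\sum_ix_i=\tfrac12\sum_{v\in V}\sum_{r<r'}|\nu_{v,r}-\nu_{v,r'}| .
$$

Form the same double sum with all $n$ eigenvalues of $\gamma$. It is at most $\log\Delta(\gamma)$, because a product of $j$ eigenvalues is bounded by $|\wedge^j\gamma|_v$. For any real $\nu$, the triangle inequality gives
$$
\sum_{r<r'}|\nu_{v,r}-\nu_{v,r'}|\le(M-1)\sum_r|\nu_{v,r}-\nu| .
$$
Applying this to each of the remaining $n-M$ eigenvalues, we find that
\begin{equation}\label{eq:xbar}
\bar x\Big(1+\frac{n-M}{M-1}\Big)\le\log Y,\quad\hbox{that is,}\quad e^{\bar x}\le Y^{\frac{M-1}{n-1}}.
\end{equation}

We use the standard fact that the number of $\omega\in F$ with $|\omega|_v\le r_v$ for all $v$ is $\ll1+\prod_vr_v$. Throughout the family, $|\omega_i|_v\ll\exp\sum_{r\le i}\nu_{v,r}$ for $v\in V$. By \eqref{eq:unit}, the product of these bounds over $V$ is $\asymp e^{x_i}$. In particular, $\omega_M$ takes $O(1)$ values.

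Order the other indices so that $x_{i_1}\le\dots\le x_{i_{M-1}}$. Suppose that two members $c,c'$ of the family have the same coefficients $\omega_M,\omega_{i_1},\dots,\omega_{i_{l-1}}$. Then $c-c'$ involves only $M-l$ prescribed monomials. For $v\notin V$ the roots of $c$ and $c'$ are within $\vre_v$ of $1$. So the $j$-th Taylor coefficient of $c-c'$ at $1$ has size at most $C_v\vre_v^{M-j}$, where $C_v$ is a constant equal to $1$ for almost all $v$.

A polynomial with $M-l$ prescribed monomials is determined by its Taylor coefficients of orders $0,\dots,M-l-1$ at $1$. Indeed, the matrix of this linear map is equivalent to a Vandermonde matrix, and only finitely many such integer matrices occur. After enlarging finitely many of the $C_v$, we deduce that
$$
|\omega_{i_l}-\omega'_{i_l}|_v\le C_v\vre_v^{\,l+1}\qquad(v\notin V).
$$
So there are $\ll1+e^{x_{i_l}}\vre^{l+1}$ choices for $\omega_{i_l}$ once the earlier coefficients are fixed.

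Put $L=\min\{\log(1/\vre),\bar x/(M^2-1)\}$. By Lemma \ref{l:concave}, $x_{i_l}\ge(l+1)L$. Hence the size of the family is
$$
\ll\prod_{l=1}^{M-1}\big(1+e^{x_{i_l}-(l+1)L}\big)\ll\exp\Big(\bar x-\tfrac{(M-1)(M+2)}2L\Big).
$$
If $L=\log(1/\vre)$, then \eqref{eq:xbar} gives the first term of the lemma. Otherwise $\bar x=(M^2-1)L$, and the exponent equals $\frac{M(M-1)}2L$. This gives the second term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:count}]
There are at most $n$ scalar matrices in $\SL_n(F)$. Consider a conjugacy class which meets \eqref{eq:set} and whose minimal polynomial has degree $M\ge2$. Its first block has size $M$, so the number of free entries is at least
$$
\sum_{i=2}^M(n-i+1)=\tfrac12(M-1)(2n-M).
$$
At the cost of a factor $O(Y^\delta)$, we may replace the condition $\Delta(\gamma)\le Y$ by conditions $\Delta_v(\gamma)\ll Y_v$ with $\prod_vY_v\ll Y$.

We apply Theorem \ref{th:class}, with $\Sigma$ consisting of $V$, the Archimedean places and the places where $\vre_v<1$. For $v\in V$ we take $\cB_v$ as in Lemma \ref{l:local}. For $v\in\Sigma\setminus V$ we take $\cB_v=\{h:|h-1|_v\le\vre_v\}$. At the Archimedean places we enlarge $Y_v$ and $\vre_v$ by a constant factor, to allow for conjugation by $\cU$.

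Then $Q\ll Y$ and $C^{|\Sigma|}\ll\vre^{-\delta}$. For $v\in\Sigma\setminus V$, each free entry is confined to a set of measure $\ll\vre_v$. By Lemma \ref{l:local} and \eqref{eq:unit}, the class contributes
$$
\ll(Y/\vre)^\delta\,Y\vre^{(M-1)(2n-M)/2}.
$$
Only $O(1)$ classes share a given minimal polynomial. So by Lemma \ref{l:poly}, the total contribution of degree $M$ is
$$
\ll(Y/\vre)^\delta\,Y\Big(\big(Y\vre^{n^2-1}\big)^{\frac{M-1}{n-1}}+\vre^{(M-1)(n-M)}\Big)\ll(Y/\vre)^\delta\big(Y^2\vre^{n^2-1}+Y\big).\qedhere
$$
\end{proof}

\section{Proof of equidistribution for single translates}

In this section we prove Theorem \ref{th:mix}. We decompose $f$ by scales, as is usual for estimates in the Wasserstein metric (compare \cite{B}), and at each scale we split $g$ into two factors. Theorem \ref{th:count} controls the first factor, and the spectral gap controls the second. The same division of labour appears in work on optimal lifting \cite{GK}.

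Let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$. Put $\Phi^*(g)=\Phi(g^{-1})$ for real $\Phi$, and $P\Phi(\Gamma g)=\sum_\gamma\Phi(\gamma g)$. Let $P_0\Phi$ be the projection of $P\Phi$ to $L^2_0(\Gamma\backslash G)$. Unfolding gives
\begin{equation}\label{eq:unfold}
\begin{aligned}
\sum_{\gamma}(\Phi_1*[g]*\Phi_2^*)(\gamma)&=\langle\pi(g^{-1})P\Phi_1,P\Phi_2\rangle,\\
\cE(\Phi_1*[g]*\Phi_2^*)&=\langle\pi(g^{-1})P_0\Phi_1,P_0\Phi_2\rangle .
\end{aligned}
\end{equation}
We use three known facts.

\smallskip
(a) The function $\Delta$ is submultiplicative, bi-$K$-invariant and invariant under inversion. For $K$-invariant vectors $\phi,\phi'$ in the regular representation $\lambda$ of $G_V$, Harish-Chandra's estimate and \cite{CHH} give
$$
|\langle\lambda(g)\phi,\phi'\rangle|\ll\Delta(g)^{-1+\delta}\|\phi\|_2\|\phi'\|_2 .
$$

(b) There is $\ell_0$ such that for $K^1$-invariant $\phi,\phi'\in L_0^2(\Gamma\backslash G)$ and $g\in G_V$,
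\begin{equation}\label{eq:decay}
|\langle\pi(g)\phi,\phi'\rangle|\ll\Delta(g)^{-2/(n^2-1)}\cS(\phi)\cS(\phi').
\end{equation}
Here $\cS$ is the $L^2$ Sobolev norm of order $\ell_0$ at the Archimedean places of $V$. Indeed, by strong approximation no factor $\SL_n(F_v)$ has invariant vectors in $L^2_0$. Let $\sigma_1\ge\dots\ge\sigma_n$ be the normalized singular values of $g_v$. For $n\ge3$, the local matrix coefficients decay like $(\sigma_1/\sigma_n)^{-1/2+\delta}$ by \cite{Oh}. This is at most $\Delta_v^{-4/n^2+\delta}$, since $\Delta_v\le(\sigma_1/\sigma_n)^{n^2/8}$. For $n=2$, the bound $7/64$ towards the Ramanujan conjecture \cite{BB} gives the decay $\Delta_v^{-25/32+\delta}$ (see \cite[\S2.5]{MV}). Both exponents exceed $2/(n^2-1)$, and the local bounds multiply as in \cite[\S3]{GMO}.

\smallskip
(c) On a real Lie group, for every $\ell$, the Dirac mass $[e]$ is a finite sum of terms $D*\varphi$, and also a finite sum of terms $\varphi*D$. Here $D$ is a distribution supported at $e$, and $\varphi$ is a compactly supported density of class $C^\ell$ (see \cite{DL}).

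\smallskip
Let $\chi_r$ be the indicator function of the ball of radius $r$ about $e$ in $G_T$, normalized to have integral one. We always take $r\le r_0$, where $r_0$ is a small constant.

\begin{lemma}\label{l:L2}
Let $\psi,\varphi$ range over a $0$-bounded family, and let $\Delta(b)^2\asymp r^{-d}$. Then
$$
\big\|P\big(\chi_r\otimes(\psi*[b]*\varphi)\big)\big\|_2\ll r^{-\delta}.
$$
\end{lemma}

\begin{proof}
We may replace $\psi$ and $\varphi$ by a fixed nonnegative bi-$K$-invariant majorant $\psi_0$. Put $\beta=\psi_0*[b]*\psi_0$. By (a), $\|\beta\|_2\ll\Delta(b)^{-1+\delta}$. Applying (a) once more,
$$
(\beta*\beta^*)(g)\ll\Delta(g)^{-1+\delta}\Delta(b)^{-2+\delta},
$$
and this function vanishes unless $\Delta(g)\ll\Delta(b)^2\asymp r^{-d}$. Also $\chi_r*\chi_r^*\ll r^{-d}$, and it is supported in a ball of radius $O(r)$. We use \eqref{eq:unfold}, and Theorem \ref{th:count} with $\vre^{n^2-1}\asymp r^d$. Summing over dyadic $Y\ll r^{-d}$, we get
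$$
\|P(\chi_r\otimes\beta)\|_2^2\ll r^{-\delta}\sum_YY^{-1}(Y^2r^d+Y)\ll r^{-\delta}.\qedhere
$$
\end{proof}

Let $A^+\subset G_V$ be the semigroup of diagonal matrices whose entries have non-increasing absolute values at each place. It is generated by a compact set, $\Delta$ is multiplicative on it, and $G_V=KA^+K$.

\begin{lemma}\label{l:split}
There is $\ell_1$ such that, for $\psi,\psi'$ in an $\ell_1$-bounded family and $b_1,b_2\in A^+$,
$$
\psi*[b_1b_2]*\psi'=\sum_i\psi_i*[b_1]*\varphi_i*[b_2]*\psi_i' .
$$
The number of terms is bounded, and $\psi_i,\varphi_i,\psi'_i$ lie in an $\ell_0$-bounded family independent of $b_1$ and $b_2$.
\end{lemma}

\begin{proof}
Let $U^-$ be the lower unitriangular group and $B$ the upper triangular group in $\SL_n$. Conjugation by $b_1$ does not expand $U^-$, and conjugation by $b_2^{-1}$ does not expand $B$.

At the Archimedean places, apply (c) to $U^-$ and to $B$. This writes $[e]$ as a finite sum of terms $D^-*\varphi^-*\varphi^+*D^+$. Since $U^-\times B\to\SL_n$ is an open embedding, $\varphi^-*\varphi^+$ is a compactly supported function of class $C^{\ell_0}$. Insert this sum between $[b_1]$ and $[b_2]$, and move $D^-$ to the left and $D^+$ to the right. They become $b_1D^-b_1^{-1}$ and $b_2^{-1}D^+b_2$, which have bounded order and bounded coefficients. We absorb them in $\psi$ and $\psi'$.

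At the finite places, $\psi*[b_1]$ is right invariant under $K^1\cap U^-$, and $[b_2]*\psi'$ is left invariant under $K^1\cap B$. The Haar probability measures of these two groups convolve to that of $K^1$. We may therefore insert the latter between $[b_1]$ and $[b_2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mix}]
Write $g=kbk'$ with $b\in A^+$, and absorb $k$ and $k'$ in $\psi$ and $\psi'$. Put $N=\Delta(b)^2$ and $\beta=\psi*[b]*\psi'$. If $f'$ is bounded and supported in a fixed compact set, then
\begin{equation}\label{eq:triv}
\cE(f'\otimes\beta)\ll\|f'\|_\infty .
\end{equation}
To see this, majorize $|f'|$ by $\|f'\|_\infty\,\rho*\rho^*$ for a fixed $\rho\in C_c(G_T)$, and apply the first line of \eqref{eq:unfold} and the Cauchy--Schwarz inequality.

Fix a large integer $J$, and put $r_j=r_0N^{-j/(dJ)}$ for $0\le j\le J$. Define $f_0=f$ and $f_{j+1}=f_j-\chi_{r_j}*f_j$, so that
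$$
f=\sum_{j=0}^J\chi_{r_j}*f_j+f_{J+1}.
$$
The $f_j$ are supported in a fixed compact set and have Lipschitz norm $O_J(1)$. Hence $\|f_{j+1}\|_\infty\ll r_j$. In particular $\|f_j\|_\infty\ll r_jN^{1/J}$ for $j\le J$. By \eqref{eq:triv}, $f_{J+1}$ contributes $O(N^{-1/d})$.

For $j\le J$, write $b=b_1b_2$ with $b_1,b_2\in A^+$ and $\Delta(b_1)^2\asymp r_j^{-d}$. Then $\Delta(b_2)^2\asymp Nr_j^d$. By Lemma \ref{l:split}, $(\chi_{r_j}*f_j)\otimes\beta$ is a sum of boundedly many terms $\Phi_1*[b_2]*\Phi_2^*$, where
$$
\Phi_1=\chi_{r_j}\otimes(\psi_i*[b_1]*\varphi_i),\qquad\Phi_2^*=f_j\otimes\psi_i' .
$$
Differentiating $P\Phi_1$ only differentiates $\varphi_i$. So Lemma \ref{l:L2} gives $\cS(P_0\Phi_1)\ll N^\delta$. Clearly $\cS(P_0\Phi_2)\ll\|f_j\|_\infty$. Since $d\ge n^2-1$, it follows from \eqref{eq:unfold} and \eqref{eq:decay} that
$$
\cE\big((\chi_{r_j}*f_j)\otimes\beta\big)\ll(Nr_j^d)^{-1/d}\,r_jN^{\delta+1/J}=N^{-1/d+\delta+1/J}.
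$$
Summing over $j$ and taking $J$ large completes the proof.
\end{proof}

\section{Completion of the proofs}\label{sec:last}

Sharp cut-offs require a bound for the volume of thin shells.

\begin{lemma}\label{l:shell}
Suppose that $R$ contains an Archimedean place $v$. There is $c>0$ such that for compact $\Omega\subset G_T$, $t\ge0$ and $\eta\in(0,1]$,
$$
m(\{g\in\Omega\times G_V:\ |\log H(g)-t|\le2\eta\})\ll\eta^ce^{(1+\delta)\alpha t}.
$$
\end{lemma}

\begin{proof}
Let $\cU_v$ be a small ball about $e$ in $\SL_n(F_v)$. Averaging over right translates by $\cU_v$ and using \eqref{eq:alpha}, we reduce to the following claim. For $g\in\SL_n(F_v)$, let $p_g(u)=\|\tau(gu)\|^2/\|\tau(g)\|^2$, with the Euclidean norm. Then the set of $u\in\cU_v$ for which $p_g(u)$ lies in a given interval of length $O(\eta)$ has measure $O(\eta^c)$, uniformly in $g$.

The $p_g$ and the constants span a finite-dimensional space of real analytic functions. By \cite[Prop.~3.4]{KM}, every $p$ in this space satisfies $|p|<\eta\sup_{\cU_v}|p|$ only on a subset of $\cU_v$ of measure $O(\eta^c)$. So it suffices to bound the oscillation of $p_g$ on $\cU_v$ from below.

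If there is no such bound, then some limit $A$ of matrices $\tau(g)/\|\tau(g)\|$ has $\|A\tau(u)\|$ constant on $\cU_v$, and hence on the whole group. Bounded polynomials are constant and $\SL_n(F_v)$ is generated by unipotent subgroups, so $A\tau(u)=A$ for all $u$. Thus $A$ vanishes on the sum $E$ of the nontrivial irreducible summands of $\tau$. But $\tau(g)$ has determinant one on $E$ and is the identity on a fixed complement. So $\|\tau(g)|_E\|\gg\|\tau(g)\|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $N=e^{\alpha t}$. Let $f$ be Lipschitz and supported in a fixed compact set, and write $\|f\|_{\Lip}$ for its $1$-H\"older norm. Let $w$ be smooth with $w^{(k)}\ll_k\eta^{-k}$, where $\eta\in(0,1]$. Put $\Phi(g)=w_t(g)f(g_Tx)$. By (c) and the bi-$K^1$-invariance of $\Phi$, this function is a finite sum of terms
$$
\psi*\Phi'*\psi'=\int_{G_V}\Phi'(\cdot,g)\otimes(\psi*[g]*\psi')\,dm_V(g).
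$$
Here $\psi,\psi'$ lie in a fixed $\ell_1$-bounded family, and $\Phi'$ is a two-sided derivative of $\Phi$ of bounded order at the Archimedean places of $V$. All two-sided derivatives of $\log H$ of positive order are bounded. Hence $\|\Phi'(\cdot,g)\|_{\Lip}\ll\eta^{-C}\|f\|_{\Lip}$ for some constant $C$. Also $\Phi'(\cdot,g)=0$ unless $\log H(g)<t+O(1)$.

We apply Theorem \ref{th:mix} and split the integral at $\Delta(g)^2=N$. On the lower part we use $m_V(\{\Delta\le Y\})\ll Y^{2+\delta}$, and on the upper part we use \eqref{eq:alpha}. This gives
\begin{equation}\label{eq:lip}
E_t(f,x)\ll\eta^{-C}\|f\|_{\Lip}\,N^{1-1/d+\delta}.
\end{equation}
Applying \eqref{eq:lip} to a fixed majorant, with $t+1$ in place of $t$, we also get
\begin{equation}\label{eq:sup}
E_t(f,x)\ll\|f\|_\infty N^{1+\delta}
\end{equation}
for every cut-off $w$ and every bounded $f$ supported in a fixed compact set.

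Now let $f\in C^a(\Omega)_1$. For $r\le1$, put
$$
f^r(y)=\inf_{y'}\big(f(y')+r^{a-1}\dist(y,y')\big).
$$
These functions are supported in a fixed compact set. They satisfy $\|f^r\|_{\Lip}\ll r^{a-1}$ and $\|f-f^r\|_\infty\le r^a$. Take $r=N^{-1/d}$. Applying \eqref{eq:lip} with $\eta=1$ to $f^r$, and \eqref{eq:sup} to $f-f^r$, proves (1).

Let $w$ be the sharp cut-off. If $R$ has no Archimedean place, then no derivatives are needed above, and $w_t$ is invariant under a fixed open subgroup of $G_T$. So \eqref{eq:lip} holds with $\eta=1$, and the same argument gives (2) with $a_0=1$.

Otherwise, approximate $w$ by a smooth cut-off which differs from it only on $[-\eta,0]$. The difference is majorized by a difference of two translates of the smooth cut-off, supported in $[-2\eta,2\eta]$. By \eqref{eq:lip} and Lemma \ref{l:shell}, every Lipschitz $f'$ supported in a fixed compact set satisfies
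$$
E_t(f',x)\ll N^{1+\delta}\big(\eta^c\|f'\|_\infty+\eta^{-C}N^{-1/d}\|f'\|_{\Lip}\big).
$$
Apply this to $f'=f^{r/2}-f^r$ for dyadic $r\in[N^{-1/d},1]$, and to $f'=f^1$ with $r=1$. Choose $\eta=(rN^{1/d})^{-1/(C+c)}$ and put $a_0=c/(C+c)$. For $a\le a_0$, each of these $O(1+\log N)$ terms is
$$
\ll N^{1+\delta}r^a(rN^{1/d})^{-a_0}\le N^{1-a/d+\delta}.
$$
The remainder has supremum $O(N^{-a/d})$ and is handled by \eqref{eq:sup}. This proves (2).

For (3), let $Z$ be the set of points $\gamma x\in\Omega$ with $w_t(\gamma)\ne0$. By (1), applied to a majorant, $|Z|\ll N^{1+\delta}$. Let $f$ be a small fixed multiple of $\dist(\cdot,Z\cup(G_T\setminus\Omega))^a$. Then $f\in C^a(\Omega)_1$, and its orbit sum vanishes. On the other hand, $f\gg N^{-a/d-\delta}$ on at least half of a fixed ball in $\Omega$. By \eqref{eq:alpha}, $|E_t(f,x)|\gg N^{1-a/d-\delta}$. This holds for all large $t$ and every $\delta>0$, so the uniform boundedness principle provides a single $f$ as in (3).
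\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ratio}]
By \eqref{eq:alpha}, the integral involving $f_2$ is $\gg e^{(1-\delta)\alpha t}$, and the one involving $f_1$ is $O(e^{(1+\delta)\alpha t})$. The estimate now follows from \eqref{eq:main}. If $R=V$, both integrals factor over $G_T\times G_V$, and the last assertion follows because $G_T$ is unimodular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:char}]
The matrices with characteristic polynomial $\chi$ fall into $O_n(1)$ conjugacy classes under $\GL_n(\QQ)$. Apply Theorem \ref{th:class} to each class, with $\Sigma=\{\infty\}$ and $\cB_\infty$ a ball of radius $O(Y)$. There are at most $n(n-1)/2$ free entries, so $\mu_\infty\ll Y^{n(n-1)/2}$.
\end{proof}

\end{document}
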